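\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\sA}{\mathscr A}
\newcommand{\sP}{\mathscr P}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
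\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Sym}{\operatorname{Sym}}
\renewcommand{\bar}{\overline}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{RC-positive vector bundles on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a holomorphic vector bundle over a compact complex manifold of dimension at least three carries an RC-positive Hermitian metric exactly when its dual is not pseudo-effective. As a consequence, Yang's conjecture on RC-positivity, a counterpart of the Griffiths conjecture, holds in every dimension other than two. The case of surfaces remains open. Our theorem extends to higher rank the criterion which characterizes positive Chern scalar curvature.
\end{abstract}

\maketitle
{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

This paper is about the weakest kind of curvature positivity for a holomorphic vector bundle, and about the obstruction to it.

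For line bundles the obstruction is known. Yang \cite{Y1} proved that positive Chern scalar curvature can be achieved on a compact complex manifold precisely when the canonical bundle fails to be pseudo-effective. His argument has two steps. Lamari's duality \cite{La} converts the failure of pseudo-effectivity into positivity on average, and Gauduchon's conformal method \cite{Ga} converts positivity on average into pointwise positivity. The argument applies to any line bundle, and it gave the converse of the Andreotti--Grauert theorem in top degree \cite{Y2}.

The corresponding notion in higher rank was introduced in \cite{Y3}, in the proof of Yau's conjecture on positive holomorphic sectional curvature. A Hermitian holomorphic vector bundle $(E,h)$ over $X$ is \emph{RC-positive} if for every $x\in X$ and every nonzero $\xi\in E_x$ there is $v\in T_xX$ with $R(v,\bar v,\xi,\bar\xi)>0$. We call $E$ RC-positive if it has such a metric. Let $\PP(E)$ be the bundle of lines in $E$, let $L_E\to\PP(E)$ be the tautological line bundle, and put $\sO_E(1)=L_{E^*}^{-1}$. We say that $E^*$ is \emph{pseudo-effective} if the line bundle $L_E^{-1}$ is. The following conjecture goes back to \cite{Y3}; see also \cite{Wu}.

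\begin{conjecture}[Yang]\label{conj}
For a holomorphic vector bundle $E$ over a projective manifold of dimension $n$, the following are equivalent:
\begin{enumerate}
\item $E$ is RC-positive;
\item $\sO_E(1)$ is $(n-1)$-positive;
\item $\sO_E(1)$ is $(n-1)$-ample;
\item $E^*$ is not pseudo-effective.
\end{enumerate}
\end{conjecture}

Each condition implies the next. The difficulty is to return from a condition on a tautological line bundle, which at best provides a Finsler metric, to a Hermitian metric on $E$. The conjecture holds in rank one by \cite{Y1,Y2}. For $n=1$ it is the Griffiths conjecture on curves, proved in \cite{Um,CF}. Li--Zhang--Zhang \cite{LZZ} constructed metrics of positive mean curvature, which are RC-positive, under the stronger assumption that the minimal slope of $E$ is positive for some Gauduchon metric. Starting from a uniform version of (2), Wu \cite{Wu} obtained RC-positive metrics on $\Sym^kE\otimes\det E$ and on high symmetric powers of $E$. On the other hand, the Griffiths conjecture itself was recently disproved \cite{DX,OAI}, so Finsler positivity does not always yield Hermitian positivity. The converse of the Andreotti--Grauert theorem also fails in intermediate degrees \cite{Ot}.

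Our main result needs no algebraicity or K\"ahler assumption.

\begin{theorem}\label{main}
Let $E$ be a holomorphic vector bundle over a compact complex manifold $X$ of dimension $n\ge3$. The following are equivalent:
\begin{enumerate}
\item $E$ has a smooth RC-positive Hermitian metric;
\item the line bundle $L_E$ is RC-positive;
\item $L_E$ has positive degree for some Gauduchon metric on $\PP(E)$;
\item $E^*$ is not pseudo-effective.
\end{enumerate}
\end{theorem}

The new implication is $(4)\Rightarrow(1)$. Its proof, like that of \cite{Y1}, passes from positivity on average to pointwise positivity. We first use the Poletsky--Rosay theorem \cite{Po,Ro}, which expresses positivity on average by means of holomorphic discs. Conformal changes then confine the failure of positivity to finitely many tiny balls. In higher rank this is not enough, because different vectors of a fibre need different discs. We therefore add two local constructions. The first makes the metric so eccentric on the remaining bad set that one disc serves the whole fibre (Lemma \ref{sort}). The second removes the bad set along a fine lattice of parallel discs (Lemma \ref{channel}). The use of many thin obstacles is modelled on homogenization in the sense of Cioranescu--Murat \cite{CM}.

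We record two applications.

\begin{corollary}\label{proj}
Conjecture \ref{conj} holds for all $n\ne2$. In these dimensions, $E$ is RC-positive if and only if for every line bundle $A$ one has $H^0(X,\Sym^kE^*\otimes A)=0$ for all large $k$.
\end{corollary}

\begin{corollary}\label{finite}
Let $f:Y\to X$ be a surjective holomorphic map between compact complex manifolds of the same dimension $n\ge3$. Then $E$ is RC-positive if and only if $f^*E$ is RC-positive.
\end{corollary}

\begin{remark}
Our proof does not cover surfaces; see Section \ref{open}. In Section \ref{examples} we apply Theorem \ref{main} to bundles that have no metric of positive mean curvature, such as tangent bundles of Calabi--Yau manifolds.
\end{remark}

\section{Preliminaries}

Manifolds are connected, $r$ is the rank of $E$, and $D\subset\C$ is the unit disc.

\subsection{Curvature of vector bundles}
We identify a Hermitian form with its quadratic form, and write $h(\xi)=|\xi|_h^2$. Inequalities between metrics are inequalities of forms. We allow metrics of class $C^2$. This is harmless, because on a compact manifold RC-positivity is open in the $C^2$ topology.

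The Levi form of a function is $\sL\psi(v)=\sum\psi_{k\bar l}v^k\bar v^l$. For a Hermitian metric $\gamma$ on $X$ we put $\Delta_\gamma=\tr_\gamma\sL$. We write $R_h(v)$ for the form $\xi\mapsto R(v,\bar v,\xi,\bar\xi)$ given by the Chern curvature of $h$. If $s$ is a local holomorphic section with $s(x)=\xi$, then at $x$
\begin{equation}\label{test}
R_h(v)(\xi)=-\sL(h(s))(v)+|\nabla_vs|^2\ge-\sL(h(s))(v).
\end{equation}
We mostly use this for sections which are constant in a holomorphic frame. Under a conformal change,
\begin{equation}\label{conf}
R_{e^\psi h}(v)=e^\psi\big(R_h(v)-\sL\psi(v)\,h\big).
\end{equation}

We call $h$ \emph{mean positive} at $x$ if $\tr_\gamma R_h>0$ at $x$ for some $\gamma$. This implies RC-positivity at $x$, and it holds if $R_h(v)>0$ for a single vector $v$. The condition is convex in $\gamma^{-1}$. Hence, if $h$ is mean positive at every point of a compact set, a partition of unity gives one smooth $\gamma$ that works on the whole set.

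\subsection{Positivity of line bundles}
Let $L$ be a line bundle over a compact complex manifold $M$ of dimension $m$.
\begin{enumerate}
\item $L$ is \emph{pseudo-effective} if it has a singular metric whose curvature current is positive.
\item $L$ is \emph{$q$-positive} if it has a smooth metric whose curvature has at least $m-q$ positive eigenvalues everywhere.
\item $L$ is \emph{$q$-ample} if $H^i(M,L^k\otimes\mathcal F)=0$ for every coherent sheaf $\mathcal F$, all $i>q$ and all large $k$.
\item The \emph{degree} of $L$ for a Gauduchon metric $\omega$ is $\int_Mc_1^{\rm BC}(L)\wedge\omega^{m-1}$.
\end{enumerate}
The following is part of \cite[Theorem 3.4]{Y1}.

\begin{theorem}\label{yang}
$L^{-1}$ is not pseudo-effective if and only if $L$ has positive degree for some Gauduchon metric.
\end{theorem}

The total space of $L_E$ minus its zero section is $E^\times=E\setminus\{\text{zero section}\}$. Thus $E^*$ is pseudo-effective exactly when there is a plurisubharmonic function $u\not\equiv-\infty$ on $E^\times$ with
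\begin{equation}\label{homog}
u(\zeta\xi)=u(\xi)+\log|\zeta|^2\qquad(\zeta\in\C^*).
\end{equation}

\subsection{A barrier}
We use a variant of Hopf's barrier function.

\begin{lemma}\label{barrier}
Let $R>0$ and $\Lambda\ge1$. There are $\kappa>0$ and a radial nonincreasing $C^2$ function $\phi$ on $\C^m\setminus\{0\}$, positive for $|y|<R$ and zero for $|y|\ge R$, such that
\[
\sum a^{k\bar l}\phi_{k\bar l}\ge\kappa(\phi+|\nabla\phi|)
\qquad\text{whenever }\Lambda^{-1}I\le(a^{k\bar l})\le\Lambda I .
\]
Moreover $\sL\phi(y/|y|)\to+\infty$ as $y\to0$.
\end{lemma}

\begin{proof}
Put $u=|y|^2$ and $\phi=((R^2-u)_+/u)^N$ with $N\ge3$. For $u<R^2$ let $q=1/u+1/(R^2-u)$. Then $\phi_u=-Nq\phi$, $\phi_{uu}\ge(N^2-N)q^2\phi$ and $uq\ge1$. So for large $N$
\[
\sum a^{k\bar l}\phi_{k\bar l}\ge\big(\Lambda^{-1}(N^2-N)uq^2-m\Lambda Nq\big)\phi\ge Nq\phi .
\]
Since $q\ge R^{-2}$ and $|\nabla\phi|\le2RNq\phi$, the inequality follows. Finally $\sL\phi(y/|y|)=u\phi_{uu}+\phi_u\ge q\phi$.
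\end{proof}

\section{Pseudo-effectivity and holomorphic discs}

From now on $X$ is compact of dimension $n\ge3$, and $h_0$ is a fixed smooth metric on $E$. We need two known results. In both, discs are holomorphic on a neighbourhood of $\bar D$.

\begin{theorem}[\cite{Po,Ro}]\label{rosay}
Let $u$ be an upper semicontinuous function on a complex manifold $M$. Then
\[
\hat u(p)=\inf\Big\{\frac1{2\pi}\int_0^{2\pi}u(f(e^{it}))\,dt\ :\ f:\bar D\to M,\ f(0)=p\Big\}
\]
is plurisubharmonic or identically $-\infty$.
\end{theorem}

\begin{theorem}[{see \cite[Theorem 1.2]{Fo}}]\label{tubular}
For every disc $f:\bar D\to X$ there are a disc $D'\supset\bar D$, a ball $B'\subset\C^n$ centred at $0$, and a holomorphic map $F:D'\times B'\to X$ such that $F(z,0)=f(z)$ and every $F(z,\cdot)$ is an open embedding.
\end{theorem}

\begin{definition}
A \emph{tube} is a pair $(\Phi,G)$ of the following kind. The map $\Phi$ is an open holomorphic embedding into $X$ of a neighbourhood of $\bar D\times\bar B$, where $B\subset\C^{n-1}$ is a ball centred at $0$. We use $(z,w)\in\C\times\C^{n-1}$ as coordinates on its image. The bundle $E$ is trivial there, and $G$ is a smooth metric on it with
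\[
R_G(\p_z)>0\ \text{ on }\bar D\times\bar B,\qquad G>2h_0\ \text{ on }\p D\times\bar B .
\]
\end{definition}

\begin{proposition}\label{tubes}
Suppose that $E^*$ is not pseudo-effective. There are finitely many tubes $(\Phi_j,G_j)$ such that the open sets $O_j=\Phi_j(\frac12D\times\frac12B_j)$ have the following property: for every $x\in X$ and every nonzero $\xi\in E_x$,
\begin{equation}\label{cover}
x\in O_j\quad\text{and}\quad G_j(\xi)<h_0(\xi)\qquad\text{for some }j.
\end{equation}
\end{proposition}

\begin{proof}
The unit sphere bundle of $h_0$ is compact. So it suffices to find, for given $x$ and $\xi$, a tube with $\Phi(0,0)=x$ and $G(\xi)<h_0(\xi)$.

Apply Theorem \ref{rosay} to $u=\log h_0$ on $E^\times$. The envelope satisfies \eqref{homog}, so it is identically $-\infty$. Hence there are a disc $f$ with $f(0)=x$ and a nowhere vanishing holomorphic section $s$ of $f^*E$ with $s(0)=\xi$ and
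\[
\frac1{2\pi}\int_0^{2\pi}\log h_0(s(e^{it}))\,dt<\log h_0(\xi)-\log7 .
\]
Take $F$ as in Theorem \ref{tubular}, shrinking $D'$ if necessary. The bundle $F^*E$ is trivial, and it has a holomorphic frame whose first vector restricts to $s$ on $D'\times\{0\}$. Choose a harmonic function $\tau$ on $\C$ with $6h_0(s)<e^\tau<7h_0(s)$ on $\p D$. In this frame put
\[
G(\eta)=e^{-|z|^2/10}\Big(e^{\tau(z)}|\eta_1|^2+C\sum_{i\ge2}|\eta_i|^2\Big).
\]
Then $R_G(\p_z)=G/10$ and $G(\xi)=e^{\tau(0)}<h_0(\xi)$. On $\p D\times\{0\}$ we have $h_0(\eta)\le2h_0(s)|\eta_1|^2+C'\sum_{i\ge2}|\eta_i|^2$. So $G>2h_0$ near this circle if $C$ is large.

It remains to make the disc embedded. For small $a=(a_0,a_1)\in\C^{2n}$ put $f_a(z)=F(z,a_0z+a_1z^2)$. The equations $f_a(z_1)=f_a(z_2)$, with $z_1\ne z_2$, define a submanifold of codimension $n$ in the space of $(a,z_1,z_2)$. Likewise $f_a'(z)=0$ defines a submanifold of codimension $n$ in the space of $(a,z)$. As $n>2$, for almost every $a$ the map $f_a$ is an injective immersion near $\bar D$. Fix such a small $a$. Choose holomorphic maps $e_1,\dots,e_{n-1}$ from a neighbourhood of $\bar D$ to $\C^n$ whose images under the fibre derivative of $F$ complete $f_a'$ to a frame of $f_a^*TX$. Then
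\[
\Phi(z,w)=F\Big(z,\ a_0z+a_1z^2+\sum w_ie_i(z)\Big)
\]
is an open embedding near $\bar D\times\bar B$ for a small ball $B$. The matrix of $G$ depends only on $z$, so $(\Phi,G)$ is the required tube.
\end{proof}

\section{The conformal method}

In this section we move the failure of positivity into small balls of a standard form.

\begin{definition}
A \emph{defect} of a metric $h$ on $E$ is a pair $(K,\Omega)$, with $K$ compact and $\Omega\supset K$ open, such that $h$ is RC-positive on $X\setminus K$ and mean positive on $\Omega\setminus K$.
\end{definition}

The pair $(X,X)$ is a defect of every metric, and $\Omega$ can always be shrunk towards $K$.

\begin{definition}
A \emph{well} of $h$ is a closed coordinate ball $W=\{|x|\le1\}$, with a holomorphic frame of $E$, such that near $\p W$
\[
h=a(t)\,g,\qquad t=\log|x|^2 .
\]
Here $g$ is a constant metric, $a(0)=1$, $a'(0)>0$ and $a''(0)<0$. We call $a'(0)$ the \emph{slope} of the well.
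\end{definition}

For a function $a(t)$ we have
\begin{equation}\label{radial}
\sL a(x)=a'',\qquad \sL a(v)=a'\,|v|^2/|x|^2\quad\text{for }v\perp x .
\end{equation}

Fix a Hermitian metric on $X$, with distance $d$ and balls $B(x,\lambda)$. Given a defect $(K,\Omega)$, fix compact sets $K_1,K_2\subset\Omega$ with $K\subset\Int K_1$ and $K_1\subset\Int K_2$. For $\lambda>0$ choose a maximal $4\lambda$-separated subset $\{y_i\}$ of $K_1$. A \emph{$\lambda$-net} is any choice of points $x_i\in B(y_i,\lambda)$. It has $O(\lambda^{-2n})$ points, they are $2\lambda$-separated, and every point of $K_1$ is within $5\lambda$ of one of them. Throughout we put
\[
q=4n+1.
\]

\begin{lemma}\label{wells}
Let $(K,\Omega)$ be a defect of $h$, and let $\eps>0$. For all small $\lambda$ and every $\lambda$-net $\{x_i\}$ there is a metric $h'$ with disjoint wells $W_i$ such that:
\begin{enumerate}
\item $x_i\in W_i\subset B(x_i,\lambda^q)\subset K_2$, the slope of $W_i$ is at most $\eps$, and its constant metric $g_i$ satisfies $e^{-\eps}h\le g_i\le e^\eps h$ on $W_i$;
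\item $e^{-\eps}h\le h'\le e^\eps h$, and $h'=h$ outside $K_2$;
\item $h'$ is RC-positive outside $\bigcup W_i$, and mean positive on $K_2\setminus\bigcup W_i$.
\end{enumerate}
The frames of the wells can be taken from a fixed finite family of local frames.
\end{lemma}

\begin{proof}
Choose $\gamma$ with $\tr_\gamma R_h>0$ on $K_2\setminus\Int K_1$. At each $x_i$ take holomorphic coordinates $x^{(i)}$, centred and orthonormal at $x_i$, obtained from a fixed finite atlas by affine changes. In these coordinates $\Delta_\gamma$ is uniformly elliptic. Let $\phi$ be given by Lemma \ref{barrier} with $R=6$, and put
\[
\psi=-A\lambda^2\sum_i\phi(x^{(i)}/\lambda).
\]
For small $\lambda$ it is supported in $K_2$. Away from the $x_i$ we have $-\Delta_\gamma\psi\ge0$, and $-\Delta_\gamma\psi\ge cA$ on $K_1$, with $c>0$ independent of $\lambda$. Fix $A$ large, independently of $\lambda$. By \eqref{conf}, $e^\psi h$ is mean positive on $K_2\setminus\{x_i\}_i$.

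We now modify this metric near $x_i$. Write $x=x^{(i)}$, $y=x/\lambda$ and $t=\log|y|^2$. On $\{|y|\le1/2\}$ we have $e^\psi h=e^{-A\lambda^2\phi(y)}h^\flat$. The metrics $h^\flat$ are bounded in $C^2$ and bounded below, uniformly in $\lambda$ and $i$, because only boundedly many other terms of $\psi$ contribute. So $R_{h^\flat}(v)\ge-C_1|v|^2h^\flat$. By Lemma \ref{barrier} we can fix $t_0\le-2$ with $A\,\sL\phi(y/|y|)>C_1$ at $t=t_0$. Define a $C^2$ function $f(t)$ by
\[
f=-\phi\quad(t\ge t_0),\qquad f''(t)=f''(t_0)\,t_0^2/t^2\quad(t\le t_0).
\]
For $t\le t_0$ we have
\[
0<f'\le C,\qquad |f|\le C|t|,\qquad Ae^{-t}f''(t)\le Ae^{-t_0}f''(t_0)<-C_1 .
\]
Put $p=A\lambda^2f$. By \eqref{conf} and \eqref{radial}, the curvature of $e^ph^\flat$ in the radial direction is positive definite for $t\le t_0$.

Let $\rho=\lambda^q$. Using a cut-off function at scale $\rho$, replace $h^\flat$ on $\{|x|\le\rho\}$ by a metric which equals the constant $h^\flat(0)$ on $\{|x|\le\rho/2\}$. Its first derivatives are $O(1)$ and its second derivatives are $O(\rho^{-1})$, so its curvature is $O(\rho^{-1})$. On $\{\rho/8\le|x|\le\rho\}$,
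\[
-\sL p(x/|x|)\ge\frac{c\,\lambda^2}{\rho^2(\log\lambda)^2},
\]
which is much larger than $\rho^{-1}$. So the radial curvature is still positive definite there.

Let $W_i=\{|x|\le\rho/4\}$. Near $\p W_i$ we have $0<p'=O(\lambda^2)$ and $p''+(p')^2<0$. Hence $W_i$, rescaled to the unit ball, is a well of slope $O(\lambda^2)$. Inside $W_i$ we replace $p$ by a $C^2$ function of $x$ of size $O(\lambda^2|\log\lambda|)$, without changing it near $\p W_i$. All the changes made to $h$ are $O(\lambda^2|\log\lambda|)$ in the uniform norm, and the lemma follows.
\end{proof}

Next we choose the net in general position with respect to the tubes of Proposition \ref{tubes}. For $x=\Phi_j(z,w)$ with $(z,w)\in\bar D\times\bar B_j$, let $D_j(x)=\Phi_j(\bar D\times\{w\})$. Since the $O_j$ cover $X$, every point $x$ lies on some $D_j(x)$.

\begin{lemma}\label{generic}
For all small $\lambda$ there is a $\lambda$-net such that
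\[
d\big(D_j(x_i),D_k(x_l)\big)>\lambda^{q-1}
\]
whenever $i\ne l$ and both discs are defined.
\end{lemma}

\begin{proof}
Put $\delta=\lambda^{q-1}=\lambda^{4n}$, and choose the points one at a time. The discs through the points already chosen can be covered by $O(\lambda^{-2n}\delta^{-2})$ balls of radius $\delta$. Fix one such ball and an index $j$. The points $x$ for which $D_j(x)$ comes within $\delta$ of this ball have their $w$-coordinate in a set of diameter $O(\delta)$, so they fill a volume $O(\delta^{2n-2})$. As $n\ge3$, the total excluded volume is $O(\lambda^{-2n}\delta^2)=O(\lambda^{6n})$. This is less than the volume of $B(y_i,\lambda)$.
\end{proof}

\section{Two local constructions}

\subsection{Making the metric eccentric}
The model for the first construction is the metric $(1-\eta|w|^2)|\xi|^2+T|w_1\xi_1+w_2\xi_2|^2$ over a ball in $\C^2$. It is RC-positive for every $T$, as one sees by taking $v$ with $v_1\xi_1+v_2\xi_2=0$. We show that this behaviour can be placed inside any well of small slope.

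\begin{lemma}\label{sort}
Given $T>0$ and $\eta\in(0,1)$, there is $\sigma_0>0$ with the following property. Let $W$ be a well with constant metric $g$ and slope $\sigma\le\sigma_0$, and let $\sP$ be a two-dimensional space of linear forms on $\C^r$. Then there are a metric $H$ on $W$, equal to the given one near $\p W$, a compact set $K'$, and an open set $\Omega'$ with $K'\subset\Omega'\subset\Int W$, such that:
\begin{enumerate}
\item $H$ is RC-positive on $W\setminus K'$ and mean positive on $\Omega'\setminus K'$;
\item at each point of $K'$ we have $H\ge(1-\eta)g+T|\theta|^2$ for some $\theta\in\sP$ with $\|\theta\|_g=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\alpha_1,\alpha_2$ be a $g$-orthonormal basis of $\sP$. For $x\in\C^n$ write $w=(x_1,x_2)$ and $\theta_x=x_1\alpha_1+x_2\alpha_2$, so that $\|\theta_x\|_g=|w|$.

Fix a smooth function $\nu_0$ on $[0,\infty)$ with $\nu_0(0)>0$, $\nu_0'>0$, and $\nu_0(u)=u$ for $u\ge1$. Put $\nu=\nu_0(|x|^2)$. There are $c\in(0,1)$ and $c_1>0$ such that
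\begin{equation}\label{nu}
\sL(|w|^2/\nu)(v)\ge c_1|v|^2,\qquad\sL\log\nu(v)\ge c_1|v|^2
\end{equation}
for $|x|\le1$, $|w|\le c$ and $v\in\C^2\times\{0\}$. Indeed, both forms are positive definite where $w=0$. Fix also a nondecreasing $C^2$ function $\vartheta$ on $\R$ with $\vartheta(u)=u_+^6$ for $u\le1/2$ and $\vartheta(u)=1$ for $u\ge1$. Let $T_1\ge T/c^2$ be a large constant, specified in Step 4 independently of $\sigma$.

Put $\ell=\sigma^{-1/2}$. Extend the germ of $a$ at $0$ to a $C^2$ function on $(-\infty,0]$ such that:
\begin{itemize}
\item $a''<0$ and $0<a'\le4\sigma$ on $[-3\ell,0]$, and $a''=-\sigma/\ell$ on $[-3\ell,-\ell]$;
\item $|a'|+|a''|\le C\sigma$ for $t\le-3\ell$, and $a$ is constant for $t\le-3\ell-1$.
\end{itemize}
With $c_0=(2\sup|\vartheta''|)^{-1}$, define
\[
k(t)=T_1\,\vartheta\Big(\frac{-\ell-t}{\ell}\Big),\qquad
\beta(t)=\frac{c_0}{\ell}\,\vartheta\Big(\frac{-2\ell-t}{\ell}\Big).
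\]
Let $\rho=e^{-3\ell/2}$ and $\nu_\rho=\rho^2\nu_0(|x|^2/\rho^2)$, so that $\nu_\rho=|x|^2$ for $t\ge-3\ell$. We set
\[
H=A\,g+k(t)\frac{|\theta_x|^2}{\nu_\rho},\qquad A=a(t)-\beta(t)\frac{|w|^2}{\nu_\rho}.
\]
Since $\sigma\ell=1/\ell$, we have $A=1+O(1/\ell)$. In Steps 1--3 we apply \eqref{test} to a constant section $\xi$ with $g(\xi)=1$. We take $\sigma$ small throughout.

\emph{Step 1: the region $-2\ell\le t\le0$.} Here $\beta=0$. Put $m=|\theta_x(\xi)|^2/|x|^2\le1$. This function is constant on complex lines through $0$, so
\begin{equation}\label{dir1}
\sL(H(\xi))(x)=a''+k''m .
\end{equation}
As $n\ge3$, there is $v\perp x$ with $|v|=|x|$ and $\theta_v(\xi)=0$. For this vector
\begin{equation}\label{dir2}
\sL(H(\xi))(v)=a'+(k'-k)m .
\end{equation}
For $t\ge-\ell$ we have $k=0$, and \eqref{dir1} is negative. For $t<-\ell$ put $u=(-\ell-t)/\ell\in(0,1]$. Then
\[
|k''|\le CT_1u^4\ell^{-2},\qquad |k''|\le Ck\,(u\ell)^{-2}.
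\]
If $u\le\ell^{-1/3}$, the first bound gives $|k''|\le CT_1\ell^{-10/3}<\ell^{-3}=\sigma/\ell$, so \eqref{dir1} is negative. If $u\ge\ell^{-1/3}$ and $km\le4\sigma$, the second bound gives $|k''|m\le4C\sigma\ell^{-4/3}<\sigma/\ell$, so \eqref{dir1} is again negative. If $km>4\sigma$, then \eqref{dir2} is negative because $k'\le0$. Hence $H$ is RC-positive in this region.

\emph{Step 2: the region $-3\ell\le t\le-2\ell$.} Here $k$ is constant and $|\beta''|\le\sigma/(2\ell)$. So for every $\xi$,
\[
\sL(H(\xi))(x)=a''-\beta''|w|^2/|x|^2<0 .
\]
Thus $H$ is mean positive.

\emph{Step 3: the inner ball, near $w=0$.} From now on we use $x/\rho$ as coordinate and call it $x$. On $\{|x|\le1\}$,
\[
H=Ag+T_1|\theta_x|^2/\nu,\qquad A=a-c_0\ell^{-1}|w|^2/\nu ,
\]
and the first and second derivatives of $a$ are $O(\ell^{-2})$. By \eqref{nu}, $\sL A(v)<0$ for $|w|\le c$ and all nonzero $v\in\C^2\times\{0\}$. For the holomorphic function $F(x)=\theta_x(\xi)$ we have
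\[
\nu\,\sL(|F|^2/\nu)(v)=-|F|^2\sL\log\nu(v)+|\p_vF-F\p_v\log\nu|^2 .
\]
Choose a nonzero $v\in\C^2\times\{0\}$ for which the last term vanishes. Then $\sL(H(\xi))(v)<0$. So $H$ is RC-positive on $\{|x|\le1,\ |w|\le c\}$.

\emph{Step 4: the inner ball, for $c/2\le|w|\le c$.} Restrict $H$ to the complex line through $x$ with direction $v=(w/|w|,0)$. On this line $\theta_x$ is a multiple of a fixed form. So $H$ is diagonal in a constant frame, with entries $A$ and $A+A_1$, where $A_1=T_1|w|^2/\nu$. By Step 3, $\sL\log A(v)<0$. Also $\sL\log A_1(v)=-\sL\log\nu(v)\le-c_1$. Therefore, in the direction $v$,
\begin{align*}
\sL\log(A+A_1)&=\frac{A\,\sL\log A+A_1\sL\log A_1}{A+A_1}+\frac{AA_1|\p\log(A_1/A)|^2}{(A+A_1)^2}\\
&\le\frac{-c_1A_1+C}{A+A_1},
\end{align*}
where $C$ is independent of $T_1$ and of small $\sigma$. Since $A_1\ge T_1c^2/4$, this is negative if $T_1$ is large. Hence $R_H(v)>0$, and $H$ is mean positive.

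Take $K'=\{|x|\le1,\ |w|\ge c\}$ and $\Omega'=\{|x|^2<e^\ell,\ |w|>c/2\}$. Steps 1--4 give (1). On $K'$ we have $A\ge1-\eta$ and $\nu\le1$, which gives (2) with $\theta=\theta_x/|w|$.
\end{proof}

\subsection{Removing a defect along a tube}

\begin{lemma}\label{channel}
Let $Q=\bar D\times\bar B\subset\C\times\C^{n-1}$, where $B$ is a ball and $n\ge3$. Let $h$ and $G$ be metrics on a trivial bundle near $Q$. Let $K\subset D\times B$ be compact and $\Omega\supset K$ open. Assume that:
\begin{enumerate}
\item $h$ is RC-positive on $Q\setminus K$ and mean positive on $\Omega\setminus K$;
\item $R_G(\p_z)>0$ on $Q$;
\item $G<h$ on $K$, and $G>h$ on $\p D\times\bar B$.
\end{enumerate}
Then there is a metric which is RC-positive on $Q$ and equals $h$ outside a compact subset of $D\times B$.
\end{lemma}

\begin{proof}
The new metric will be built from a lattice of discs $\{w=\text{const}\}$ with small spacing $\lambda$. As we approach such a disc, the metric first rises to a metric $h_1\ge h$ and then drops almost to $G$. All other choices are made before $\lambda$.

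\emph{Step 1: data on $Q$.} Choose a smooth function $0\le\chi\le1$, equal to $1$ near $K$, with compact support in $\Omega\cap(D\times B)\cap\{G<h\}$. The compact set $Q_1=Q\setminus\Int\{\chi=1\}$ is disjoint from $K$. Choose $\gamma$ with $\tr_\gamma R_h>0$ on $Q_1\cap\supp\chi$. Choose $r_1<r_2<r_3<1$ such that $G>h$ for $|z|\ge r_1$; then $\supp\chi\subset\{|z|<r_1\}$. Let $\chi_0(z)\in[0,1]$ be smooth, compactly supported in $D$, and equal to $1$ near $\{|z|\le r_3\}$. Let $u(z)\ge0$ be smooth, and positive exactly for $|z|<r_2$.

Use a partition of unity on $Q$ to glue the following metrics:
\begin{align*}
&h\ \text{ on }\{G<h\}, && h+G\ \text{ on }\{|z|<r_2\}\setminus\supp\chi,\\
&(1+u)G\ \text{ on }\{r_1<|z|<r_3\}, && h\ \text{ on }\{|z|>r_2\}.
\end{align*}
The result is a metric $h_1\ge h$. It equals $h$ near $\supp\chi$ and near $\{|z|\ge r_3\}$. It equals $(1+u)G$ near $\{|z|=r_2\}$, and $h_1>G$ for $|z|<r_2$. Put $S=h_1-G$ for $|z|\le r_2$ and $S=0$ for $|z|\ge r_2$. This form is of class $C^2$, and it vanishes to second order on $\{|z|=r_2\}$.

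By (2) there are $\delta,\mu\in(0,1)$ such that, for $|z|\le r_2$ and every constant $\tau\in[0,1]$,
\begin{equation}\label{core}
R_{G+\tau S}(\p_z)\ge\mu\,(G+\tau S)\qquad\text{if }\tau\le\delta\text{ or }|z|\ge r_2-\delta .
\end{equation}
Let $e$ be the trace of the Euclidean metric with respect to $\gamma$. By compactness there are $\eps>0$ and $A>0$ such that:
\begin{gather}
\max_{|v|=1}R_h(v)(\xi)\ge2\eps h(\xi)\quad\text{for all $\xi$, on }Q_1,\label{m1}\\
\tr_\gamma R_h+(A\chi-2\eps e)h>0\quad\text{on }\supp\chi.\label{m2}
\end{gather}
Below, $C_0$ denotes constants depending only on $h,h_1,G,\gamma$, and $M$ is a constant which is large in terms of these data.

\emph{Step 2: functions of $y\in\C^{n-1}$.} On such functions, $\Delta_\gamma$ acts through the $w$-block of $\gamma^{-1}$ at any point of $Q$. These operators are uniformly elliptic. We choose four functions.

(a) A function $U$ with compact support in $\{|y|<1/2\}$, and a number $\delta_1\in(0,1/4)$, such that
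\[
\sL U(v)\le\eps|v|^2\ \text{ everywhere},\qquad \sL U(v)\le-M|v|^2\ \text{ for }|y|\le\delta_1 .
\]
To get $U$, multiply $-\eps'\log(|y|^2+\tau)$ by a cut-off function equal to $1$ for $|y|\le1/4$. Take first $\eps'$, then $\tau$, then $\delta_1$ small.

(b) A smooth nonincreasing function $b$ of $|y|^2$, with $b=1$ for $|y|\le\delta_1/2$ and $b=0$ for $|y|\ge\delta_1$.

(c) A $C^2$ function $0\le c\le1$, vanishing for $|y|\ge\delta_1/2$, such that
\[
c\ge1-\delta\ \text{ for }|y|\le\delta_1/4,\qquad \Delta_\gamma c\ge\kappa(c+|\nabla c|)\ \text{ for }|y|\ge\delta_1/4 ,
\]
with $\kappa>0$. For $|y|\ge\delta_1/4$ we take a multiple of the function of Lemma \ref{barrier} with $R=\delta_1/2$.

(d) A $C^2$ function $P$, periodic for the lattice $\Gamma=(\Z+i\Z)^{n-1}$, with $\Delta_\gamma P\le-1$ at all points at distance at least $\delta_1/4$ from $\Gamma$. To get $P$, take the function of Lemma \ref{barrier} with $R=2n$, modify it in $\{|y|<\delta_1/4\}$ to remove the pole, sum its translates, and multiply by a large negative constant.

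\emph{Step 3: the metric.} A \emph{cell} is a ball of radius $\lambda/2$, centred at a point $\lambda\nu\in\lambda\Gamma$, whose closure lies in $B$. In a cell we put $y=w/\lambda-\nu$, and regard $U,b,c$ as functions of $w$. Outside the cells we set them equal to $0$. For small $\lambda$, every ball $\{|w-\lambda\nu|<\lambda/2\}$ that meets the projection of $\supp\chi$ is a cell. Define
\begin{gather*}
H=e^\psi H_0,\qquad H_0=h+b\,(h_1-h)-c\,S,\\
\psi=\lambda^2\big(\chi_0U+A\chi P(w/\lambda)\big).
\end{gather*}
Where $c>0$ we have $b=1$, and $H_0=G+(1-c)S$ if $|z|\le r_2$. So $H_0$ is a metric, bounded above and below in terms of $h,h_1,G$. Also $H=h$ outside a compact subset of $D\times B$. For $v=(v_z,v')$,
\[
\sL\psi(v)=\chi_0\,\sL U(v')+A\chi\,\sL P(v')+O(\lambda)|v|^2,\qquad \sL\psi(\p_z)=O(\lambda^2),
\]
where derivatives of $U$, $P$ and $c$ are always taken in $y$.

\emph{Step 4: positivity for small $\lambda$.} We use \eqref{test} with constant sections, and \eqref{conf}. Call a point \emph{inner} if $w$ lies in a cell, $|y|<\delta_1$ and $|z|<r_3$. At all other points $H_0$ and $h$ have the same $2$-jet.

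\emph{Case 1: the point is not inner and not in $\supp\chi$.} Then $\sL\psi(v)\le(\eps+O(\lambda))|v|^2$, and $H$ is RC-positive by \eqref{m1}.

\emph{Case 2: the point is in $\supp\chi$, and it is not inner or has $|y|\ge\delta_1/2$.} Again $H_0$ and $h$ have the same $2$-jet. By (a) and (d), $-\Delta_\gamma\psi\ge A\chi-\eps e-O(\lambda)$. So $H$ is mean positive by \eqref{m2}.

\emph{Case 3: the point is inner, not in $\supp\chi$, and $|y|\ge\delta_1/2$.} Since $n-1\ge2$, there is a unit vector $v=(0,v')$ with $v'\perp y$. Then $\p_vb=0$ and $\sL b(v)\le0$. As $h_1\ge h$, we get $R_{H_0}(v)\ge-C_0H_0$. Since $\sL\psi(v)\le-M+O(\lambda)$, it follows that $R_H(v)>0$.

In the remaining cases the point is inner and $|y|<\delta_1/2$, so that $H_0=h_1-cS$ nearby.

\emph{Case 4: $|z|>r_2$.} Here $H_0=h_1$ and $\chi=0$. For any unit vector $v=(0,v')$ we get $R_H(v)>0$ as in Case 3.

\emph{Case 5: $|z|\le r_2$, and $|y|\le\delta_1/4$ or $|z|\ge r_2-\delta$.} Here $H_0=G+(1-c)S$, and $c$ does not depend on $z$. So $R_H(\p_z)>0$ by \eqref{core}.

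\emph{Case 6: $|z|\le r_2-\delta$ and $|y|\ge\delta_1/4$.} On this region $S$ is uniformly positive definite. By (c), for small $\lambda$,
\[
\Delta_\gamma\big(cS(\xi)\big)\ge\lambda^{-2}(\Delta_\gamma c)\,S(\xi)-C_0\big(\lambda^{-1}|\nabla c|+c\big)|\xi|^2\ge0 .
\]
Hence $\tr_\gamma R_{H_0}\ge-C_0H_0$. By (a) and (d), $-\Delta_\gamma\psi\ge M/C_0-O(\lambda)$. So $H$ is mean positive.

These cases cover $Q$.
\end{proof}

\section{Existence of RC-positive metrics}

\noindent\emph{The proof of Theorem \ref{main}.}
$(1)\Rightarrow(2)$. Give $L_E$ the metric induced by an RC-positive metric on $E$. Given $\xi\neq0$ in $E_x$, take $v$ with $R_h(v)(\xi)>0$ and a local holomorphic section $s$ with $s(x)=\xi$ and $\nabla s(x)=0$. By \eqref{test}, the curvature of $L_E$ at $[\xi]$ is positive on the image of $v$ under the differential of $[s]$.

$(2)\Rightarrow(3)$. In rank one, RC-positivity and mean positivity agree. So the curvature of $L_E$ has positive trace for some Hermitian metric on $\PP(E)$. The Gauduchon metric in its conformal class \cite{Ga} gives $L_E$ positive degree.

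$(3)\Leftrightarrow(4)$. This is Theorem \ref{yang}.

$(4)\Rightarrow(1)$. Fix the tubes of Proposition \ref{tubes}. We define subsets $\sA_0,\dots,\sA_{r-1}$ of the bundle of Hermitian inner products on the fibres of $E$. Let $g$ be an inner product on $E_x$.
\begin{itemize}
\item $g\in\sA_0$ if $x\in O_j$ and $g>G_j(x)$ for some $j$.
\item $g\in\sA_k$, for $k\ge1$, if there are a plane $\sP\subset E_x^*$ and numbers $T>0$, $\eta\in(0,1)$ such that $(1-\eta)g+T|\theta|^2\in\sA_{k-1}$ for all $\theta\in\sP$ with $\|\theta\|_g=1$.
\end{itemize}
By induction, each $\sA_k$ is open, because the unit sphere of $\sP$ is compact. Each $\sA_k$ is also \emph{increasing}: if $g\in\sA_k$ and $g'\ge g$, then $g'\in\sA_k$. For this, note that $\|\theta\|_{g'}=1$ implies $\|\theta\|_g\ge1$.

\medskip
\noindent\emph{Claim 1.} For every $x\in X$ we have $h_0(x)\in\sA_{r-1}$.

\smallskip
For a subspace $V\subset E_x$ let $d_V$ be the $h_0$-distance to $V$. Say that $g$ \emph{dominates on} $V$ if for every nonzero $\xi\in V$ there is $j$ with $x\in O_j$ and $G_j(\xi)<g(\xi)$. We prove by induction on $k$ that
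\[
g\text{ dominates on }V,\ \ \dim V=k+1\quad\Longrightarrow\quad g+Td_V^2\in\sA_k\ \text{ for large }T.
\]
By \eqref{cover}, the claim is the case $V=E_x$ and $g=h_0(x)$.

If $k=0$, then $g-G_j$ is positive on the line $V$ for some $j$. So $g-G_j+Td_V^2$ is positive definite for large $T$.

Let $k\ge1$. By compactness, $(1-\eta)g$ dominates on $V$ for some $\eta\in(0,1)$. Choose a plane $\sP\subset E_x^*$ which restricts injectively to $V$. For $\theta\in\sP$ with $\|\theta\|_g=1$, the space $V_\theta=V\cap\ker\theta$ has dimension $k$, and $d_{V_\theta}^2\le C_\theta(d_V^2+|\theta|^2)$. By induction,
\[
(1-\eta)g+T(d_V^2+|\theta|^2)\in\sA_{k-1}
\]
for large $T$. Since $\sA_{k-1}$ is open and increasing, one $T$ works for all such $\theta$. Put $g'=g+Td_V^2/(1-\eta)$. If $\theta\in\sP$ has $\|\theta\|_{g'}=1$, then $\|\theta\|_g\ge1$, so $(1-\eta)g'+T|\theta|^2\in\sA_{k-1}$. Hence $g'\in\sA_k$, as required.

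\medskip
\noindent\emph{Claim 2.} Let $k\ge1$, and let $h$ have a defect $(K,\Omega)$ with $h(x)\in\sA_k$ for all $x\in K$. Apply Lemma \ref{wells} with $\eps$ and $\lambda$ small. Then the resulting metric can be changed inside its wells to a metric $H$ which has a defect $(K',\Omega')$, with $\Omega'$ inside the wells and $H(x)\in\sA_{k-1}$ for all $x\in K'$.

\smallskip
Shrink $\Omega$ so that $h(x)\in\sA_k$ on $\Omega$. The set $\{h(x):x\in K_2\}$ is compact, and $\sA_{k-1}$ is open and increasing. So there are $T$ and $\eta$ with the following property. If $\eps$ and $\lambda$ are small, then for each well $W_i$ there is a plane $\sP_i$, constant in the frame of $W_i$, such that
\[
(1-\eta)g_i+T|\theta|^2\in\sA_{k-1}
\]
at every point of $W_i$, for all $\theta\in\sP_i$ with $\|\theta\|_{g_i}=1$. Take also $\eps\le\sigma_0(T,\eta)$, and apply Lemma \ref{sort} in each well. This proves Claim 2.

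\medskip
Start with $h_0$ and its defect $(X,X)$. By Claim 1 we can apply Claim 2 successively for $k=r-1,\dots,1$. We obtain a metric with values in $\sA_0$ on the compact set of its defect. Apply Lemma \ref{wells} once more, and call the result $h$.

In each of these $r$ applications of Lemma \ref{wells} we take $e^\eps\le2$, and we use a net given by Lemma \ref{generic}. We let $\lambda_1$ be the parameter of the first application and $\lambda\le\lambda_1$ that of the last, both small. All changes after the first application take place inside the first wells. Hence
\begin{equation}\label{outside}
h\le2h_0\quad\text{outside the first wells}.
\end{equation}

Let $W_i\subset B(x_i,\lambda^q)$ be the last wells. Since $\sA_0$ is open, for small $\eps$ and $\lambda$ each $W_i$ has an index $j=j(i)$ with $W_i\subset O_j$ and $h>G_j$ on $W_i$. Put
\[
Q_i=\Phi_j\big(\bar D\times\{|w-w(x_i)|\le C\lambda^q\}\big),
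\]
where $C$ depends only on the tubes and is so large that $W_i\subset\Int Q_i$.

\medskip
\noindent\emph{Claim 3.} The sets $Q_i$ are pairwise disjoint, and $G_{j(i)}>h$ on $Q_i\cap\{|z|=1\}$.

\smallskip
The set $Q_i$ lies within $O(\lambda^q)$ of $D_j(x_i)$. So disjointness follows from Lemma \ref{generic}.

The point $x_i$ lies in one of the first wells, say $W^1$, with centre $x^1$. Since $x_i\in O_j$ and $\lambda_1$ is small, $W^1$ is contained in $\Phi_j(\frac34D\times B_j)$. In particular $W^1$ misses $Q_i\cap\{|z|=1\}$. Moreover $Q_i$ lies within $O(\lambda_1^q)$ of $D_j(x^1)$. By Lemma \ref{generic}, this disc is at distance more than $\lambda_1^{q-1}$ from the centres of the other first wells, so $Q_i$ misses those wells. By \eqref{outside}, $h\le2h_0<G_j$ on $Q_i\cap\{|z|=1\}$. This proves Claim 3.

\medskip
The metric $h$ is RC-positive on $Q_i\setminus W_i$, and it is mean positive on a neighbourhood of $W_i$ with $W_i$ removed. So Lemma \ref{channel} applies to each $Q_i$, with $K=W_i$ and $G=G_{j(i)}$. The modifications have disjoint supports, and they give a $C^2$ metric which is RC-positive on all of $X$. A smooth approximation of it proves (1). \qed

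\medskip
\noindent\emph{The proof of Corollary \ref{proj}.}
Consider the four conditions of Conjecture \ref{conj}. If $E$ is RC-positive, the induced metric on $\sO_E(1)$ has $r-1$ positive eigenvalues along the fibres and at least one more in the horizontal directions. Since $\dim\PP(E^*)=n+r-1$, this gives (2). The Andreotti--Grauert theorem gives $(2)\Rightarrow(3)$; see \cite{DPS}.

Assume (3), and let $A$ be a line bundle on $X$. Then $H^n(X,\Sym^kE\otimes K_X\otimes A^{-1})=0$ for large $k$. By Serre duality, $H^0(X,\Sym^kE^*\otimes A)=0$ for large $k$.

This vanishing, for all $A$, implies (4). Indeed, if $L_E^{-1}$ were pseudo-effective, there would be an ample line bundle $A'$ on $\PP(E)$ with $H^0(\PP(E),L_E^{-k}\otimes A')\ne0$ for all $k\ge1$ \cite[V.1.4]{Na}. But $A'$ is a power of $L_E^{-1}$ twisted by a line bundle from $X$.

For $n\ge3$, Theorem \ref{main} gives $(4)\Rightarrow(1)$. For $n=1$, condition (4) means that the minimal slope of $E$ is positive, that is, $E$ is ample. Then $E$ is Griffiths positive by \cite{Um,CF}. \qed

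\medskip
\noindent\emph{The proof of Corollary \ref{finite}.}
The induced map $\PP(f^*E)\to\PP(E)$ is surjective and generically finite, and it pulls $L_E$ back to $L_{f^*E}$. By pulling back and pushing forward closed positive $(1,1)$-currents, we see that $L_E^{-1}$ is pseudo-effective if and only if $L_{f^*E}^{-1}$ is. Now apply Theorem \ref{main} on $X$ and on $Y$. \qed

\section{Some open problems}\label{open}

We used $n\ge3$ to put discs in general position (Proposition \ref{tubes} and Lemma \ref{generic}), and to find the directions in \eqref{dir2} and in Case 3 of Lemma \ref{channel}. On a surface, transverse discs cannot be separated by a small perturbation, so a different argument would be needed.

\begin{problem}
Does Theorem \ref{main} hold on compact complex surfaces?
\end{problem}

The metrics we construct oscillate on very small scales. When $E$ has additional structure, one can ask for metrics compatible with it.

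\begin{problem}
Let $X$ be a compact K\"ahler manifold whose cotangent bundle is not pseudo-effective. When is there a \emph{K\"ahler} metric which is RC-positive on $TX$?
\end{problem}

\section{Examples}\label{examples}

If $E$ has a metric which is mean positive everywhere, then so does $\det E$. In that case $\det E^*$ is not pseudo-effective, by Theorem \ref{yang}. The first two examples violate this condition, so they are not covered by \cite{LZZ}.

\begin{example}
Let $X$ be a simply connected projective manifold of dimension at least three with trivial canonical bundle. By H\"oring--Peternell \cite{HP}, neither $TX$ nor $T^*X$ is pseudo-effective. Hence:
\begin{enumerate}
\item both $TX$ and $T^*X$ are RC-positive;
\item neither has a metric of positive mean curvature.
\end{enumerate}
\end{example}

\begin{example}
Let $X\subset\mathbb P^{n+1}$ be a smooth hypersurface of degree $d$, with $3\le d\le n+1$ and $n\ge3$. By H\"oring--Liu--Shao \cite{HLS}, $TX$ is not pseudo-effective. Hence:
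\begin{enumerate}
\item $T^*X$ is RC-positive;
\item its determinant $K_X$ is anti-ample, so it has no metric of positive mean curvature.
\end{enumerate}
\end{example}

\begin{example}
Let $L$ be a line bundle on a complex torus whose constant curvature form is indefinite, and let $E=L\oplus L^{-1}$. Both summands are RC-positive. However, the function $\log|\xi_1\xi_2|$ is plurisubharmonic on $E^\times$ and satisfies \eqref{homog}. So $E^*$ is pseudo-effective and $E$ is not RC-positive. Here the vectors of the two summands can be treated separately, but the other vectors cannot. This is why Proposition \ref{tubes} has to provide a disc for every direction in the fibre.
\end{example}

\end{document}
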